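# A quasi-polynomial bound for short words of infinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a finite set of invertible $n\times n$ matrices over any field generates an infinite group, then some word of length at most $\exp\big(O((\log n\log\log n)^3)\big)$ in these matrices has infinite order. The implied constant is absolute.

## 1. Introduction

Let $L(n)$ be the least integer with the following property. For every field $F$ and every finite $S\subset \mathrm{GL}_n(F)$ generating an infinite group, some word of length at most $L(n)$ in $S\cup S^{-1}$ has infinite order.

**Known results.** Schur proved that finitely generated torsion subgroups of $\mathrm{GL}_n(\mathbb C)$ are finite. Whang [Wh, Theorem 1.1] showed, nonconstructively, that over $\mathbb C$ the length of a shortest word of infinite order is bounded in terms of $n$ and $|S|$. For $n=2$ he gave the bound $3|S|$.

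The strongest general result I know is Breuillard's "effective Schur" theorem [Br], which says that $L(n)<\infty$. It answered a question of Bartholdi and de Cornulier [BC] and follows from Breuillard's height gap theorem. Breuillard notes that the gap can be made explicit in principle, but states no bound. Chen, Hurtado and Lee [CHL] reproved the height gap theorem. Their estimate involves the length of an almost law on $\mathrm U(n)$, for which they indicate a doubly exponential bound, and a further constant for escape from subvarieties. I know of no previous bound for $L(n)$ that is even singly exponential.

**New result.** Put
$$\Theta(n)=\big(\log(n+2)\,\log\log(n+2)\big)^3 .$$
A word is *positive* if it uses no inverses.

**Theorem 1.** *There is an absolute constant $C$ such that $L(n)\le \exp(C\,\Theta(n))$ for all $n$. If $\langle S\rangle$ is not virtually unipotent, there is a positive word of infinite order within the same length bound.*

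In the terminology of [Wh], the ball of radius $\exp(C\Theta(n))$ in any finitely generated group is thus a Burnside set for its representations of degree $n$. The proof uses neither the height gap theorem nor Laurent's theorem on torsion points. It uses the classification of finite simple groups only for virtually unipotent groups.

For comparison, the affine symmetric group shows that $L(n)\ge n$. Take the $n-1$ adjacent transposition matrices, together with the matrix that sends $e_1\mapsto 2e_n$, $e_n\mapsto e_1/2$ and fixes the other basis vectors. These $n$ matrices generate an infinite group, but any $n-1$ of them are simultaneously conjugate to permutation matrices. Hence
$$\log n\le \log L(n)\le(\log n)^{3+o(1)}.$$
I do not know whether $L(n)$ is polynomially bounded.

**Method and credit.** The main case is a Zariski dense subgroup of a classical group. If a large ball consists of torsion elements, the group preserves a lattice over a number field and is almost unitary at every complex embedding. We measure elements by their failure to be unitary, rather than by word length. Arbitrary powers of a torsion element then cost almost nothing.

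We first use such a power to find $c\neq1$ with $\operatorname{rk}(c-1)$ a small fraction of $n$. This step is inspired by Blichfeldt's arguments for primitive groups [Bl] and by Babai and Seress [BS]. We then halve the rank repeatedly, never reaching zero, which is absurd. The halving step takes commutators with random conjugates, as Babai, Beals and Seress [BBS] do for permutations. It relies on semistability of lattices in the sense of Stuhler and Grayson [Gr], and on a determinant argument like Lück's [Lü].

**Conventions.** Implied constants are absolute. We write $\|\cdot\|$ for vector and operator norms, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $[y,z]=yz-zy$.

## 2. Reduction to simple algebraic groups

Let $\Gamma=\langle S\rangle$. We use three standard facts.

**(F1)** If $w$ lies in a $\Gamma$-module of dimension $N$, the span of $\Gamma w$ is spanned by the vectors $gw$ with $g$ a positive word of length less than $N$. Indeed, these spans grow strictly with the length until they are invariant.

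**(F2)** A subgroup $H\le\Gamma$ of index $m$ is generated by positive words of length less than $2m$. For each right coset $c$, choose positive words $u_c,v_c$ of length less than $m$ with $Hu_c=c$ and $cv_c=H$, taking $u_H=1$. The Schreier generators of $H$ are $u_csu_{cs}^{-1}=(u_csv_{cs})(u_{cs}v_{cs})^{-1}$.

**(F3)** If all positive words of length at most $2n$ in a finite set $S\subset M_n(F)$ are integral over $\mathbb Z$, then the ring generated by $S$ is a finitely generated $\mathbb Z$-module. This is Shirshov's theorem [Ro, §4.2], applied with the Amitsur–Levitzki identity.

Call $G\le\mathrm{SL}_n(\mathbb C)$ *standard* if it is conjugate to $\mathrm{SL}_n$ ($n\geq2$), $\mathrm{Sp}_n$ ($n\ge4$ even), $\mathrm{SO}_n$ ($n\ge7$), or an exceptional simple group in its adjoint representation. We will prove the following two statements.

**Theorem 2.** *If a finite set $S$ generates a Zariski dense subgroup of a standard group $G\le \mathrm{SL}_n(\mathbb C)$, then some positive word of length at most $\exp(O(\Theta(n)))$ has infinite order.*

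**Proposition 3.** *Every finite subgroup of $\mathrm{GL}_d(\mathbb C)$ has an orbit of size at most $\exp(O(\log^2d))$ on the lines of $\mathbb C^d$.*

*Proof of Theorem 1 from these statements.* In positive characteristic, (F3) gives a positive word of infinite order and length at most $2n$. In characteristic zero we may assume $F=\mathbb C$. Let $G$ be the Zariski closure of $\Gamma$. Its identity component $G^0$ is nontrivial, and $\Gamma\cap G^0$ is dense in it.

*Case 1: $G^0$ is not solvable.* Let $\mathfrak s$ be a simple ideal of $\operatorname{Lie}(G)$ modulo its radical. There are at most $n^2$ such ideals, and $|\operatorname{Out}(\mathfrak s)|\le6$. So a subgroup $\Gamma_1$ of index at most $6n^2$ maps to $\operatorname{Inn}(\mathfrak s)$ with dense image.

The group $\operatorname{Inn}(\mathfrak s)$ is the quotient of a standard group of degree at most $n^2$ by its finite centre. Lift the images of the generators of $\Gamma_1$ given by (F2), and apply Theorem 2 to the lifts. The resulting word also has infinite order in $\Gamma_1$. Since $\Theta(n^2)=O(\Theta(n))$, its length is as required.

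*Case 2: $G^0$ is solvable but not unipotent.* Then $G^0$ acts nontrivially on some $G$-composition factor of $\mathbb C^n$. By the theorems of Clifford and Lie–Kolchin, this factor is a direct sum of weight spaces of $G^0$, which $\Gamma$ permutes. The stabilizer of a weight space with nontrivial weight has index at most $n$, and its determinant on that space has infinite image. So one of its generators from (F2) has infinite order.

*Case 3: $G^0$ is unipotent.* Put $H=G/G^0$, and let $M\neq0$ be the abelianization of $G^0$. It is a complex $H$-module of dimension at most $n^2$. Since $H^2(H,M)=0$, we get a homomorphism $\Gamma\to M\rtimes H$, and the image of $\Gamma\cap G^0$ spans $M$.

By Proposition 3 applied to $M^*$, some subgroup $H_1\le H$ of index at most $\exp(O(\log^2n))$ preserves a hyperplane of $M$. Its preimage $\Gamma_1\le\Gamma$ acts on the quotient line by affine maps, including a nonzero translation. Consider the generators of $\Gamma_1$ from (F2). If their affine maps commute, one of them has infinite order. Otherwise the commutator of two of them is a nonzero translation. ∎

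## 3. Lattices with an almost invariant metric

Let $S$ and $G$ be as in Theorem 2, and let $\Gamma=\langle S\rangle$. Fix the absolute constants
$$A=e^{4000},\qquad j=\lceil 1600A^4\rceil .$$
The group $G$ acts on $M_n(\mathbb C)$ by conjugation. For each nontrivial irreducible summand, with highest weight $\theta$, let $W_\theta$ be the irreducible module of highest weight $j\theta$. It is a summand of $M_n(\mathbb C)^{\otimes j}$, so $\dim W_\theta\le n^{2j}$.

Choose a minimal subset $S_0\subset S$ with the same linear span as $S$ in $\operatorname{End}(\mathbb C^n\oplus\bigoplus_\theta W_\theta)$. Then $|S_0|\le n^{O(1)}$, and $S_0$ acts irreducibly on $\mathbb C^n$ and on each $W_\theta$.

In §§3–6 we assume that $\Gamma\le \mathrm{SL}_n(K)$ for a number field $K\subset\mathbb C$ of degree $D$, and that $\Gamma$ preserves an $\mathcal O_K$-lattice $\Lambda$ in $V=K^n$. This will be arranged in §7. No estimate will depend on $K$.

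Let $\mathbb E$ denote the average over the $D$ embeddings $\sigma:K\to\mathbb C$. A *metric* is a choice of Hermitian norm on each $V_\sigma=V\otimes_{K,\sigma}\mathbb C$. We often omit $\sigma$ from the notation. Put
$$\delta_\sigma(g)=\log\max(\|g\|_\sigma,\|g^{-1}\|_\sigma),\qquad \delta(g)=\mathbb E\,\delta_\sigma(g).$$
These functions are nonnegative, subadditive and invariant under inversion.

Give $V\otimes_{\mathbb Q}\mathbb C=\bigoplus_\sigma V_\sigma$ the orthogonal sum norm. The *volume* of a finitely generated subgroup of $V$ is the norm of the wedge product of a $\mathbb Z$-basis. For a $K$-subspace $E\subset V$, put
$$h(E)=\frac1D\log\operatorname{vol}(\Lambda\cap E),\qquad f(E)=h(E)-\frac{\dim E}{n}\,h(V).$$
Then $f(0)=f(V)=0$, and $f$ is bounded below because the exterior powers of $\Lambda$ are discrete. Moreover, for $g\in\Gamma$,
$$f(E+E')+f(E\cap E')\le f(E)+f(E'),\qquad f(gE)\le f(E)+n\delta(g). \tag{1}$$
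For the first inequality, extend a basis of $\Lambda\cap E\cap E'$ to bases of $\Lambda\cap E$ and $\Lambda\cap E'$. Then use $\|u\|\,\|u\wedge v\wedge w\|\le\|u\wedge v\|\,\|u\wedge w\|$ for decomposable $u,v,w$. The second inequality is immediate.

**Lemma 4.** *If $\varepsilon>0$ and $\delta(s)\le\varepsilon$ for all $s\in S_0$, then $f(E)\ge-n^3\varepsilon$ for all $E$.*

*Proof.* Let $f_1(E)=f(E)+n\varepsilon\dim E\operatorname{codim}E$ and $\mu=\inf f_1$. It suffices to show $\mu\geq0$. If $\mu<0$, choose $E$ with $f_1(E)<\min(0,\mu+n\varepsilon/2)$. Then $E\ne0,V$, so $sE\neq E$ for some $s\in S_0$. By (1) and the strict concavity of $k\mapsto k(n-k)$,
$$2\mu\le f_1(E+sE)+f_1(E\cap sE)\le f_1(E)+f_1(sE)-2n\varepsilon\le 2f_1(E)-n\varepsilon<2\mu,$$
a contradiction. ∎

For $y\in\operatorname{End}_K(V)$, let $\det'_\sigma y$ be the product of the nonzero singular values of $y$ on $V_\sigma$. Put
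$$\Lambda_y=\{v\in\Lambda:yv\in\Lambda\},\qquad \operatorname{den}(y)=\frac1D\log[\Lambda:\Lambda_y].$$
Both $\operatorname{den}(y\pm z)$ and $\operatorname{den}(yz)$ are at most $\operatorname{den}(y)+\operatorname{den}(z)$. This is because $\Lambda_{y\pm z}\supset\Lambda_y\cap\Lambda_z$ and $\Lambda_{yz}\supset\{v\in\Lambda_z:zv\in\Lambda_y\}$.

The group $y\Lambda$ has volume $\big(\prod_\sigma\det'_\sigma y\big)\operatorname{vol}(\Lambda)/\operatorname{vol}(\Lambda\cap\ker y)$. Its subgroup $y\Lambda\cap\Lambda$ has index $[\Lambda:\Lambda_y]$. Therefore
$$f(\operatorname{im}y)+f(\ker y)\le\mathbb E\log{\det}'_\sigma y+\operatorname{den}(y). \tag{2}$$

Let $0<\varepsilon\le1$. Call a finite set $T$ with $S_0\subset T\subset\Gamma$ *$\varepsilon$-small* if $\sum_{s\in T}\delta(s)\le\varepsilon^2$. Given such a set, call $\sigma$ *good* if $\delta_\sigma(s)\le\varepsilon$ for all $s\in T$, and *bad* otherwise. The proportion of bad $\sigma$ is at most $\varepsilon$. Write $\mathbb E'X=\mathbb E(1_{\rm good}X)$.

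At a good $\sigma$, let $\tilde s$ be the unitary factor in the polar decomposition of $s\in T$. For a word $w$ in $T^{\pm1}$, let $\tilde w$ be the same word in the $\tilde s$. If $w$ has length at most $t$, where $1\le t\le1/\varepsilon$, then
$$\|w-\tilde w\|\le e^{t\varepsilon}-1\le2t\varepsilon. \tag{3}$$

**Lemma 5.** *For such a word, $\operatorname{rk}(w-1)\le\mathbb E'\|\tilde w-1\|_2^2+O(n^3t\varepsilon)$.*

*Proof.* Let $r=\operatorname{rk}(w-1)$. By (2) and Lemma 4, $\mathbb E\log\det'_\sigma(w-1)\ge-2n^3\varepsilon$. At a good $\sigma$, the inequality $2\log x\le x^2-1$ and (3) give
$$2\log{\det}'_\sigma(w-1)\le\|\tilde w-1\|_2^2-r+O(nt\varepsilon).$$
At a bad $\sigma$, the left side is at most $2n(\log2+\delta_\sigma(w))$. Now average, using $\delta(w)\le t\varepsilon$. ∎

## 4. Constructing the metric

The operator $\Phi$ in the next proof is familiar from work on the joint spectral radius; see [BN].

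**Lemma 6.** *Let $n\geq 2$, let $T\subset\mathrm{SL}_n(\mathbb C)$ be finite and nonempty, and let $L\ge3$ be an integer with $\alpha:=n^3|T|(\log L)/L\le1$. Suppose all positive words of length at most $L$ in $T$ have finite order. Then for some Hermitian norm, $\log\|s^{\pm1}\|=O(\sqrt\alpha)$ for all $s\in T$.*

*Proof.* Let $N=n^2$, and define $\Phi(X)=|T|^{-1}\sum_{s\in T}s^*Xs$ on $M_n(\mathbb C)$. The trace of $\Phi^k$ is the average of $|\operatorname{tr}g|^2$ over positive words of length $k$. It therefore lies in $[0,N]$ for $k\le L$. So the coefficients of degree at most $L$ in
$$\det(1-z\Phi)^{-1}=\exp\sum_{k\ge1}\operatorname{tr}(\Phi^k)z^k/k$$
are dominated by those of $(1-z)^{-N}$, and are at most $(L+1)^N$.

Let $\lambda$ be an eigenvalue of $\Phi$ of largest modulus, and put $\rho=\max(1,|\lambda|)$. Multiplying the series by the other $N-1$ linear factors of $\det(1-z\Phi)$ gives $(1-\lambda z)^{-1}$. Comparing coefficients of $z^L$ yields $\rho^L\le(2\rho(L+1))^N$. As $L\geq 2N$, we can choose $\kappa>\rho$ with $\kappa-1=O(N(\log L)/L)$.

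The matrix $Q=\sum_{k\ge0}\kappa^{-k}\Phi^k(1)$ is positive definite and satisfies $\Phi(Q)\le\kappa Q$. In the norm it defines, $\sum_s\|s\|_2^2\le\kappa n|T|$. The singular values $t_i(s)$ of each $s$ have product $1$, so
$$\sum_{s,i}\big(t_i(s)^2-1-2\log t_i(s)\big)\le(\kappa-1)n|T|=O(\alpha).$$
Every term is nonnegative. Hence $|\log t_i(s)|=O(\sqrt\alpha)$. ∎

The next estimate does not depend on the order of $x$.

**Lemma 7.** *Let $x\in\Gamma$ have finite order and eigenvalues in $K$. Suppose $\delta_\sigma(x)\le\varepsilon\le1$ for every $\sigma$. Then there is a metric $\|\cdot\|'$ for which $x$ is unitary at every $\sigma$, and*
$$\delta'(g)\le\delta(g)+O(n^4\varepsilon^{1/8})\qquad(g\in\Gamma).$$

*Proof.* We may assume $x$ is not scalar. Write $v=\sum v_\lambda$ according to the eigenspaces of $x$, and put $\|v\|'^2=\sum\|v_\lambda\|^2$. Let $t_\sigma$ be the maximum of $|\log(\|v\|'/\|v\|)|$ on $V_\sigma\setminus\{0\}$. Then $\delta'\le\delta+2\,\mathbb E t_\sigma$.

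Let $\gamma_\sigma\le2$ be the least distance between distinct eigenvalues of $x$ on $V_\sigma$. Since $\|x^*x-1\|=O(\varepsilon)$, unit eigenvectors with distinct eigenvalues have inner product $O(\varepsilon/\gamma_\sigma)$. So $t_\sigma=O(n\varepsilon/\gamma_\sigma)$ whenever $n\varepsilon/\gamma_\sigma$ is below a small absolute constant.

In all cases the projectors $\prod_{\mu\ne\lambda}(x-\mu)/(\lambda-\mu)$ have norm at most $(4/\gamma_\sigma)^n$. This gives $t_\sigma\le\log n+n\log(4/\gamma_\sigma)=O(n\gamma_\sigma^{-1/8})$. Using the first bound when it applies, and the second otherwise, we get
$$t_\sigma=O(n^2\varepsilon^{1/8}\gamma_\sigma^{-1/4}).$$

There are at most $n^2$ ratios of eigenvalues. It thus suffices to prove $\mathbb E|1-\sigma\zeta|^{-1/4}=O(1)$ for every root of unity $\zeta\in K$ of order $M>1$. For $|i|\le M/2$ we have $|1-e^{2\pi\sqrt{-1}\,i/M}|\ge4|i|/M$. So the proportion of conjugates of $\zeta$ within distance $\gamma\le2$ of $1$ is zero unless $M\ge4/\gamma$. In that case, by inclusion–exclusion, it is at most
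$$\gamma/2+2^{\omega(M)+1}/\varphi(M)=O(\gamma+M^{-1/2})=O(\gamma^{1/2}),$$
where $\omega(M)$ counts the prime divisors of $M$. This tail bound gives the required moment bound. ∎

## 5. A first element of small rank

**Lemma 8.** *Let $P$ be a nonempty finite set of primes. Some positive word $x$ in $S$, of length at most $\prod_{p\in P}2n^{2p}$, has either infinite order or order divisible by every $p\in P$.*

*Proof.* Choose a field automorphism $\tau_p$ of $\mathbb C$ that raises every root of unity of order prime to $p$ to its $p$th power. Define
$$\phi_p(g)=\operatorname{tr}(g^p)-\tau_p(\operatorname{tr}g)\qquad(g\in\Gamma).$$
This vanishes if $g$ has finite order prime to $p$. The translates of $\phi_p$ span a space of dimension at most $n^{2p}+n^2\le 2n^{2p}$. By (F1), applied to the span of the right translates of $\prod_p\phi_p$, it suffices to show that this product is not identically zero.

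Embed $\Gamma$ in a product of general linear groups by $g\mapsto(g,(\tau_pg)_{p\in P})$. Let $\Gamma_0$ be the preimage of the identity component of the Zariski closure. This component is irreducible, $\Gamma_0$ is dense in it, and the $\phi_p$ extend to regular functions on it. So it suffices to show that no single $\phi_p$ vanishes on $\Gamma_0$. Note that $\Gamma_0$ has finite index in $\Gamma$, and hence is dense in $G$.

Let $\varpi$ be the highest weight of the $G$-module $\mathbb C^n$. The function $\operatorname{tr}(g^p)$ is a linear combination of irreducible characters of $G$, in which the character of highest weight $p\varpi$ has coefficient $1$. These characters remain irreducible and distinct on $\Gamma_0$. On the other hand, $\tau_p\circ\operatorname{tr}$ is an irreducible character of $\Gamma_0$ of degree $n$.

If $\phi_p$ vanished on $\Gamma_0$, linear independence of irreducible characters would force the module of highest weight $p\varpi$ to have dimension $n$. By Weyl's dimension formula its dimension is larger. ∎

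A *spectral projector* of a diagonalizable matrix will mean the projector onto a sum of eigenspaces along the remaining ones.

**Lemma 9.** *Let $x\in\Gamma$ have eigenvalues in $K$ and finite order divisible by every $p\in P$. Then for some $p\in P$ there is a power $a$ of $x$, of order $p$, all of whose spectral projectors $\pi$ satisfy*
$$\operatorname{den}(\pi)\le n\log n\,\log p\,/\,|P|.$$

*Proof.* Let $\lambda$ be a uniformly random eigenvalue of $x$, counted with multiplicity. Write $\lambda=\prod_q\lambda_q$, where $q$ runs over primes and $\lambda_q$ has $q$-power order. The chain rule for Shannon entropy, and the fact that conditioning does not increase entropy, give Han's inequality
$$\sum_{p\in P}H\big(\lambda_p\mid(\lambda_q)_{q\ne p}\big)\le H(\lambda)\le\log n.$$
Choose $p$ whose term is at most $(\log n)/|P|$. Let $a$ be a power of $x$ of order $p$.

Let $V=\bigoplus V_\mu$ be the eigenspace decomposition of the prime-to-$p$ part of $x$. Let $V_\mu'$ be a largest eigenspace of $a$ in $V_\mu$, and put $d=n-\sum\dim V_\mu'$. The eigenvalue of $a$ corresponding to $\lambda$ is a function of $\lambda_p$. Every discrete random variable $X$ satisfies $H(X)\ge1-\max_\xi\Pr(X=\xi)$. Applying this conditionally gives $d/n\le(\log n)/|P|$.

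The projector onto the $\zeta$-eigenspace of $a$ is $p^{-1}\sum_{i=0}^{p-1}\zeta^{-i}a^i$. So $\Lambda/\Lambda_\pi$ is killed by $p$, and can be computed after tensoring with $\mathbb Z_{(p)}$. The analogous formula for the prime-to-$p$ part of $x$ shows that $\Lambda_{(p)}=\bigoplus_\mu(\Lambda_{(p)}\cap V_\mu)$.

Since $\pi$ acts on each $V_\mu'$ as $0$ or $1$, the module $(\Lambda_\pi)_{(p)}$ contains $\bigoplus_\mu(\Lambda_{(p)}\cap V_\mu')$. The quotient of $\Lambda_{(p)}$ by this sum is free of rank $Dd$. Hence $[\Lambda:\Lambda_\pi]\le p^{Dd}$. ∎

**Lemma 10.** *Let $a\in\Gamma$ have finite order and eigenvalues in $K$, and be unitary at every $\sigma$. Suppose $\operatorname{den}(\pi)\le\beta$ for all its spectral projectors. Let $b=gag^{-1}$, where $S_0\cup\{a,g\}$ is $\varepsilon$-small and $\varepsilon\le1/8$. Then*
$$\operatorname{rk}(aba^{-1}b^{-1}-1)\le100\beta+O(n^3\varepsilon).$$

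*Proof.* Let $\pi,\pi'$ be spectral projectors of $a$, and put $y=[\pi,g\pi'g^{-1}]$. Then $\operatorname{den}(y)\le4\beta$. The matrices $2\pi-1$ and $2\pi'-1$ are unitary, and
$$4y=[2\pi-1,\;g(2\pi'-1)g^{-1}].$$
So $\|y\|_\sigma\le\frac12e^{2\delta_\sigma(g)}$. Now (2) and Lemma 4 give
$$\operatorname{rk}(y)\log2\le4\beta+O(n^3\varepsilon).$$
At every good $\sigma$ it follows that
$$\|[\pi,\tilde g\pi'\tilde g^{-1}]\|_2^2\le\tfrac14\operatorname{rk}(y)+O(n\varepsilon)\le\beta/\log2+O(n^3\varepsilon). \tag{4}$$

Write $a=\sum\zeta\pi_\zeta$. Form a random spectral projector $\pi$ by including each $\pi_\zeta$ independently with probability $1/2$. For any matrix $z$, the mean of $\|[\pi,z]\|_2^2$ is
$$\tfrac12\sum_{\zeta\ne\xi}\|\pi_\zeta z\pi_\xi\|_2^2\ge\tfrac18\|[a,z]\|_2^2.$$
Apply this once to $a=\tilde a$ and once to $\tilde b$. With (4), it gives $\|[a,\tilde b]\|_2^2\le64\beta/\log2+O(n^3\varepsilon)$ at every good $\sigma$. The left side equals $\|a\tilde ba^{-1}\tilde b^{-1}-1\|_2^2$, so Lemma 5 finishes the proof. ∎

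## 6. Halving the rank

We first show that a suitable random conjugate of $a$ fails to commute with $a$ often enough. The large factor $j$ in the next lemma is essential.

**Lemma 11.** *The following holds for every sufficiently small absolute $\eta>0$. Let $a\in G$ have exactly $r$ eigenvalues different from $1$, counted with multiplicity, where $1\le r\le\eta n$. Then there are words $g_1,\dots,g_N$ in $S_0$, of length at most $n^{2j}$, such that every $G$-conjugate of $a$ fails to commute with $g_iag_i^{-1}$ for at least a proportion $jr/(2n)$ of the indices $i$.*

*Proof.* As $n\ge1/\eta$, we may assume that $n$ is large. In particular $G$ is classical.

Since $a$ is not scalar, it has a nonzero component $X$ in some nontrivial irreducible summand $M$ of $M_n(\mathbb C)$. The highest weight $\theta$ of $M$ is $(1,0,\dots,0,-1)$ for $\mathrm{SL}_n$. For the other groups it is $(2,0,\dots,0)$ or $(1,1,0,\dots,0)$.

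Let $w$ be the image of $X^{\otimes j}$ under the equivariant projection $M^{\otimes j}\to W=W_\theta$. Some translate $gX$ has a nonzero component of weight $\theta$, and then $gw$ has a nonzero component of weight $j\theta$. So $w\ne0$. The centralizer of $a$ in $G$ fixes $w$.

By (F1), choose words $g_i$ in $S_0$ of length less than $N=\dim W$ such that the $g_iw$ form a basis of $W$. If a conjugate $b$ of $a$ commutes with $g_iag_i^{-1}$, then $b$ fixes $g_iw$. The number of such $i$ is therefore at most $\dim W^b\le\dim W^t$. Here superscripts denote fixed spaces, and $t$ is an element of the maximal torus conjugate to the semisimple part of $a$.

It remains to bound $\dim W^t$. Put $q=n$ for $\mathrm{SL}_n$, in which case we regard $W$ as a $\mathrm{GL}_n$-module. Put $q=\lfloor n/2\rfloor$ otherwise. The weights of $W$ are vectors in $\mathbb Z^q$ of $\ell^1$-norm at most $2j$, and their multiplicities are invariant under permuting coordinates. Call a weight *generic* if it has $2j$ nonzero coordinates, necessarily all $\pm1$.

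Nongeneric weights account for only $O(n^{2j-1})$ dimensions of $M_n(\mathbb C)^{\otimes j}$. Consider the dominant weight $(1^j,0,\dots,0,(-1)^j)$ for $\mathrm{SL}_n$, or $(1^{2j},0,\dots,0)$ otherwise, where exponents denote repetition. It lies below $j\theta$ in the dominance order, so it occurs in $W$. Thus $W$ has at least $\binom q{2j}$ generic weights. For large $n$, generic weights therefore account for at least half of $\dim W$.

Let $t_1,\dots,t_q$ be the coordinates of $t$. Put $I=\{i:t_i\ne1\}$ and $s=|I|/q$, so that $r/n\le s\le2r/n\le 2\eta$. The support of a random generic weight, counted with multiplicity, is a uniformly random $2j$-subset of $\{1,\dots,q\}$. It meets $I$ in exactly one point with probability at least $2js-4j^2s^2\ge js$. Such a weight is nontrivial on $t$. Hence $\dim W^t\le(1-jr/(2n))N$. ∎

**Proposition 12.** *There are absolute constants $\eta\in(0,1)$ and $B>0$ with the following property. Let $a\in\Gamma$, $k=\operatorname{rk}(a-1)$ and $T=S_0\cup\{a\}$. Suppose that*
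$$1\le k\le\eta n,\qquad \sum_{s\in T}\delta(s)\le n^{-B}.$$
*Then some word $a'$ of length at most $n^B$ in $T^{\pm1}$ satisfies $1\le\operatorname{rk}(a'-1)\le k/2$.*

*Proof.* The set $T$ is $\varepsilon$-small with $\varepsilon=n^{-B/2}$. All words below have length $n^{O(1)}$, independently of $B$. So for large $B$, all error terms from (3) and from Lemmas 4 and 5 for the given metric are $O(1/n)$. By taking $\eta$ small we may assume that $n$ is large.

*Step 1: a random conjugate.* Let $r\le k$ be the number of eigenvalues of $a$ different from $1$. At a good $\sigma$, all eigenvalues of $a$ have modulus at most $e^\varepsilon$, so
$$\|\tilde a-1\|_2^2=2\operatorname{Re}\operatorname{tr}(1-\tilde a)\le4r+O(1/n)\le5k. \tag{5}$$
Lemma 5 gives $k\le4r+O(1/n)$, and hence $k\le4r$.

Take the words $g_i$ from Lemma 11. Let $u$ be a product of $t=|T|n^{11}$ independent steps. Each step is the identity with probability $1/2$, and otherwise is uniform among the $2|T|$ letters $s^{\pm1}$. Choose $i$ uniformly and independently, and form the word
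$$b=ug_i\,a\,g_i^{-1}u^{-1}.$$
Conditioning on $u$ and applying Lemma 11 to the conjugate $u^{-1}au$, we obtain
$$\Pr(ab\ne ba)\ge\frac{jk}{8n}. \tag{6}$$

At a good $\sigma$, let $Q$ be the mean of $(\tilde b-1)(\tilde b-1)^*$ over $b$. Then $0\le Q\le4$, and $\operatorname{tr}Q\le5k$ by (5).

We can write $Q=\Psi^t(Q_0)$, where $0\le Q_0\le4$ and $\Psi$ averages unitary conjugation over one step. The operator $\Psi$ is self-adjoint for the Hilbert–Schmidt product, with spectrum in $[0,1]$. Since $(1-x)x^{2t}\le1/t$ on $[0,1]$,
$$\sum_{s\in T}\|\tilde sQ\tilde s^{-1}-Q\|_2^2=4|T|\,\langle(1-\Psi)Q,Q\rangle\le\frac{64|T|n}{t}=64n^{-10}. \tag{7}$$

*Step 2: a second metric.* At a good $\sigma$, put
$$R=1+\frac nkQ,\qquad\|v\|'=\|R^{-1/2}v\|.$$
At a bad $\sigma$, keep the old norm. Let $\delta',h',f'$ refer to this new metric.

We have $1\le R\le1+4n$, and (7) gives $\|\tilde sR\tilde s^{-1}-R\|\le8n^{-4}$. So $\|\tilde s^{\pm1}\|'\le1+O(n^{-4})$. Also $\|s^{\pm1}-\tilde s^{\pm1}\|'=O(\sqrt n\,\varepsilon)$. Thus for $s\in T$ we have $\delta'_\sigma(s)=O(n^{-4})$ at every good $\sigma$, and $\delta'(s)=O(n^{-4})$. Lemma 4 for the new metric gives $f'\ge-O(1/n)$.

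Let $E=\operatorname{im}(a-1)$. By (2) and Lemma 4 for the old metric, $f(E)\le k\log2+O(1/n)$. Since $\operatorname{tr}R\le6n$,
$$h(V)-h'(V)=\tfrac12\,\mathbb E'\log\det R\le\tfrac n2\log6.$$
Combining these estimates,
$$h(E)-h'(E)=f(E)-f'(E)+\frac kn\big(h(V)-h'(V)\big)\le2k. \tag{8}$$

*Step 3: $a-1$ is small where $Q$ is large.* At a good $\sigma$, let $U$ be the sum of the eigenspaces of $R$ with eigenvalue at least $A^4$. Let $\Pi$ be the orthogonal projector onto $U$. Let $m_\sigma$ be the number of singular values of $(a-1)\Pi$ that exceed $3/A$, in the old metric.

There is a subspace $U_1\subset U$ of dimension $m_\sigma$ on which $\|(a-1)v\|\ge3A^{-1}\|v\|$. On the other hand, for $v\in U$,
$$\|(a-1)v\|'\le3\|v\|'\le3A^{-2}\|v\|.$$
So $\|\cdot\|'\le A^{-1}\|\cdot\|$ on the $m_\sigma$-dimensional subspace $(a-1)U_1$ of $E_\sigma$. Since $\|\cdot\|'\le\|\cdot\|$ everywhere, comparing volumes gives
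$$h(E)-h'(E)\ge\log A\cdot\mathbb E'm_\sigma .$$
At a good $\sigma$, the matrix $(a-1)\Pi$ has norm at most $3$ and rank at most $k$. By (8),
$$\mathbb E'\|(a-1)\Pi\|_2^2\le\frac{18k}{\log A}+\frac{9k}{A^2}\le\frac k{200}. \tag{9}$$

*Step 4: the commutator.* Put $y=\tilde a-1$ and $z=\tilde b-1$. These matrices are normal, so $\|yz\|_2=\|zy\|_2$. Since $\|z\|\le2$,
$$\|[\tilde a,\tilde b]\|_2^2\le4\|yz\|_2^2\le32\|y\Pi\|_2^2+8\|y(1-\Pi)z\|_2^2. \tag{10}$$
On $U^\perp$ we have $Q\le A^4k/n$. So by (5), the mean of $\|y(1-\Pi)z\|_2^2$ over $b$ is
$$\operatorname{tr}\big(y(1-\Pi)Q(1-\Pi)y^*\big)\le5A^4k^2/n.$$
Average this over $\sigma$ and use (6). We find a word $b$, not commuting with $a$, such that
$$\mathbb E'\|y(1-\Pi)z\|_2^2\le40A^4k/j\le k/40.$$
Let $a'=aba^{-1}b^{-1}$. Then $a'\ne1$, and its length is $n^{O(1)}$. By Lemma 5, (9) and (10),
$$\operatorname{rk}(a'-1)\le\frac{32k}{200}+\frac{8k}{40}+O(1/n)\le\frac k2.\qquad∎$$

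## 7. Proof of Theorem 2

Take $\eta$ and $B$ from Proposition 12. Let $P$ consist of the first $m$ primes not dividing $n$, where
$$m=\lceil C_1\log(n+2)\log\log(n+2)\rceil$$
and $C_1$ is a large absolute constant. These primes are among the first $2m$, so $\max P=O(m\log m)$ by Chebyshev's estimate. We can therefore fix $C_1$ so that
$$100\log n\,\log(\max P)/m\le\eta/2\qquad\text{for all }n\geq2. \tag{11}$$
Put
$$L_0=\prod_{p\in P}2n^{2p},\qquad\varepsilon=\exp(-C_2\log^2n),\qquad L_1=\lceil\varepsilon^{-50}\rceil,$$
where $C_2$ is another large absolute constant. We have $\log L_0=O(m^2\log m\log n)=O(\Theta(n))$, and so $L_0L_1\le\exp(O(\Theta(n)))$. Suppose, for a contradiction, that all positive words of length at most $L_0L_1$ in $S$ have finite order.

*The lattice.* By (F3), the $\mathbb Z$-span of $\Gamma$ is finitely generated. Its $\mathbb Q$-span is a finite-dimensional algebra, whose irreducible complex representations are all defined over $\overline{\mathbb Q}$. So after conjugation, $\Gamma\le\mathrm{SL}_n(K)$ for a number field $K$. Then $\Lambda=\sum_{g\in\Gamma}g\mathcal O_K^n$ is an invariant lattice. The same construction works over any larger number field.

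*The elements.* Lemma 8 gives a positive word $x$ of length at most $L_0$. Its order is finite, hence divisible by every $p\in P$. Enlarge $K$ to contain its eigenvalues, and take $p$ and $a$ from Lemma 9.

Since $p\nmid n$ and $\det a=1$, the element $a$ is not scalar. It cannot commute with all its $\Gamma$-conjugates. Otherwise, by density, its $G$-conjugates would generate a noncentral abelian normal subgroup of $G$. By (F1) for the module $M_n(\mathbb C)$, there is a positive word $g$ of length at most $n^2\le L_0$ such that $b=gag^{-1}$ does not commute with $a$.

*The metric.* All positive words of length at most $L_1$ in $T=S_0\cup\{x,g\}$ have finite order. Apply Lemma 6 at each embedding. This gives a metric with $\delta_\sigma(s)\le n^{O(1)}L_1^{-1/3}$ for all $\sigma$ and all $s\in T$. Lemma 7 then gives a metric for which $x$ is unitary and
$$\sum_{s\in T}\delta(s)\le n^{O(1)}L_1^{-1/24}\le\varepsilon^2,$$
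provided $C_2$ is large. The power $a$ of $x$ is also unitary, so $S_0\cup\{a,g\}$ is $\varepsilon$-small.

*The descent.* Let $c_0=aba^{-1}b^{-1}\neq1$. By Lemmas 9 and 10 and by (11),
$$1\le\operatorname{rk}(c_0-1)\le\eta n/2+O(n^3\varepsilon)\le\eta n.$$
For $c\in\Gamma$, write $\Delta(c)=\delta(c)+\sum_{s\in S_0}\delta(s)$. Then $\Delta(c_0)\le5\varepsilon^2$.

As long as $\Delta(c_i)\le n^{-B}$, Proposition 12 produces $c_{i+1}\in\Gamma$ with
$$1\le\operatorname{rk}(c_{i+1}-1)\le\tfrac12\operatorname{rk}(c_i-1),\qquad\Delta(c_{i+1})\le2n^B\Delta(c_i).$$
For large $C_2$ we have $5\varepsilon^2(2n^B)^i\le n^{-B}$ for all $0\le i\le\log_2n$. The process therefore reaches $i=\lfloor\log_2n\rfloor+1$, where
$$1\le\operatorname{rk}(c_i-1)\le2^{-i}n<1.$$
This contradiction proves Theorem 2. ∎

## 8. Proof of Proposition 3

We follow the usual analysis of primitive linear groups, as in [Co]. We need these facts about finite nonabelian simple groups $Y$, which rest on the classification.

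- $Y$ is generated by two elements, so $|\operatorname{Aut}Y|\le|Y|^2$. If $Y$ is alternating, then $|\operatorname{Out}Y|\le4$.
- If $Y$ is not alternating and has a nontrivial projective complex representation of degree $d$, then $|Y|\le\exp(O(\log^2d))$. Indeed, a group of Lie type of rank $r$ over $\mathbb F_q$ has order $q^{O(r^2)}$, while $d\ge q^{cr}$ for an absolute $c>0$ by [LS].

**Irreducible quasisimple groups.** By the second fact, only covers of $A_m$ need attention, and we may take $m\ge9$. If $m=O(\log d)$, the trivial bound $m!$ suffices. This disposes of the double cover, whose faithful representations have degree at least $2^{\lfloor m/2\rfloor-1}$ by Schur's classification of spin representations.

Otherwise the representation is a constituent of a Specht module $S^\lambda$ with $\dim S^\lambda\le2d$, and $m\le d+1$. Transposing $\lambda$ if necessary, assume its first row is at least as long as its first column. Put $l=m-\lambda_1$.

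Suppose a box outside the first row is alone on its antidiagonal. Then that antidiagonal lies beyond the ends of both the first row and the first column. It must be the last one, since a box on the next would force two boxes on this one. So at least $l-1$ boxes lie on antidiagonals of size at least $2$.

Filling the antidiagonals successively, each in an arbitrary order, gives standard tableaux. Since $k!\ge2^{k/2}$ for $k\ge2$, we get $\dim S^\lambda\ge2^{(l-1)/2}$. Hence $l=O(\log d)$.

If $\lambda$ is self-conjugate, then $m\le2l+1$ and the trivial bound suffices. If not, $S^\lambda$ is irreducible for $A_m$. By the branching rule it contains a nonzero vector fixed by $S_{m-l}$. The orbit of this vector has size at most $m^l\le\exp(O(\log^2d))$.

**General finite groups $H$.** Any irreducible constituent is induced from a primitive representation of a subgroup of index at most $d$. At the cost of a factor $d$, we may thus assume that $H$ is irreducible and primitive, with $d\ge2$. Every normal subgroup then acts isotypically, so every abelian normal subgroup lies in the scalar subgroup $Z=Z(H)$.

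Let $F$ be the Fitting subgroup, with derived subgroup $F'$ and second centre $Z_2(F)$. Then $Z(F)=Z$. The subgroup $F'\cap Z_2(F)$ is abelian and normal, hence lies in $Z$. As $F$ is nilpotent, this forces $F'\le Z$. Every element of $F\setminus Z$ is therefore conjugate to a different scalar multiple of itself, and has trace zero. So coset representatives of $Z$ in $F$ are linearly independent, and $|F/Z|\le d^2$.

It follows that $F$ is generated by $Z$ and at most $2\log_2d$ further elements. Each of these has at most $d^3$ conjugates in $H$, because a coset of $Z$ contains at most $d$ matrices of a given determinant. Hence $[H:C_H(F)]\le d^{6\log_2d}$.

Let $Q_1,\dots,Q_t$ be the components of $H$, and put $E=Q_1\cdots Q_t$. The restriction of $\mathbb C^d$ to $E$ is a multiple of $V_1\otimes\dots\otimes V_t$, where $V_i$ is a faithful irreducible $Q_i$-module of dimension $d_i\ge2$. Thus $t\le\log_2d$ and $\sum\log^2d_i\le\log^2d$.

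The generalized Fitting subgroup $FE$ contains its centralizer, so $C_H(FE)=Z$. An element that centralizes $F$ and induces an inner automorphism of every $Q_i$ therefore lies in $ZE$. Since $\operatorname{Out}Q_i$ embeds in $\operatorname{Out}(Q_i/Z(Q_i))$,
$$[H:ZE]\le d^{6\log_2d}\;t!\,\prod_i|\operatorname{Out}Q_i|\le\exp(O(\log^2d)).$$
Finally, choose in each $V_i$ a line whose $Q_i$-orbit has size at most $\exp(O(\log^2d_i))$. The tensor product of these lines has $ZE$-orbit, and hence $H$-orbit, of size at most $\exp(O(\log^2d))$. ∎

This completes the proof of Theorem 1.
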